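\documentclass{amsart}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\Ints}{\mathbb{Z}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\title{Lower bounds for Erd\H{o}s--Szekeres products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F(z)=\prod_{j=1}^n(1-z^{a_j})$, where $a_1,\ldots,a_n$ are positive integers, and let $\norm{F}_\infty$ be its maximum modulus on the unit circle. It is known that $\norm{F}_\infty\geq2\sqrt n$, and that $\norm{F}_\infty\leq\exp(O((\log n)^4))$ for suitable exponents. We prove that
\[
\norm{F}_\infty\geq\exp\bigl((\log n)^{2-o(1)}\bigr)
\]
for all exponents, and that
\[
\norm{F}_\infty\geq\exp\exp\bigl(c(\log n)^{1/8}\bigr)
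\]
for distinct exponents. We also determine the exponent in the corresponding Littlewood problem: the least possible $L_1$ norm of $\log|F|$ is $(\log n)^{2+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

Let $\Tor=\mathbb{R}/\Ints$ and $e(t)=e^{2\pi it}$. For a function $g$ on $\Tor$ and $0<p<\infty$, put
\[
\norm{g}_p=\left(\int_0^1|g(t)|^p\,dt\right)^{1/p},\qquad
\norm{g}_0=\exp\left(\int_0^1\log|g(t)|\,dt\right),
\]
and let $\norm{g}_\infty$ be the supremum of $|g|$. We identify a polynomial $F$ with the function $F(e(t))$. Then $\norm{F}_0$ is Mahler's measure of $F$, and $\norm{F}_0\leq\norm{F}_p\leq\norm{F}_\infty$. Gon\c{c}alves' inequality, and its $L_p$ versions due to Borwein, Mossinghoff and Vaaler \cite{BMV}, bound the ratio $\norm{F}_p/\norm{F}_0$ from below by means of the extreme coefficients of $F$.

We study this ratio for the products
\begin{equation}\label{eqnF}
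F(z)=\prod_{j=1}^n(1-z^{a_j}),
\end{equation}
where the $a_j$ are positive integers. Here $\norm{F}_0=1$, and Gon\c{c}alves' inequality gives $\norm{F}_2\geq\sqrt2$. Let $f(n)$ be the infimum of $\norm{F}_\infty$ over all such products, and let $f_*(n)$ be the infimum over products with distinct exponents. Erd\H{o}s and Szekeres \cite{ES} asked in 1959 how fast $f(n)$ grows. Their bound $f(n)\geq\sqrt{2n}$ was improved by Tang \cite{Tang} to
\[
f(n)\geq2\sqrt n,
\]
which appears to be the best published lower bound for either function. In the other direction, Belov and Konyagin \cite{BK} and Bourgain and Chang \cite{BC} showed, respectively, that
\begin{equation}\label{eqnUpper}
\log f(n)\ll(\log n)^4,\qquad \log f_*(n)\ll(n\log n)^{1/2}\log\log n.
\end{equation}
We prove the following lower bounds. Throughout, $c$ and $C$ denote positive absolute constants.

\begin{thm}\label{thmES}
Let $F$ be given by \eqref{eqnF}, with $n$ sufficiently large. If $0<p\leq\infty$, then
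\begin{equation}\label{eqnES1}
\norm{F}_p\geq2^{-1/p}\exp\left((\log n)^2e^{-C\sqrt{\log\log n}}\right),
\end{equation}
and if the exponents $a_j$ are distinct, then
\begin{equation}\label{eqnES2}
\norm{F}_\infty\geq\exp\exp\left(c(\log n)^{1/8}\right).
\end{equation}
\end{thm}

Thus $\log f(n)$ lies between $(\log n)^{2-o(1)}$ and $C(\log n)^4$, while $\log f_*(n)$ exceeds every power of $\log n$. In particular, no bound of the Belov--Konyagin type can be attained without repeating exponents. We do not close the gaps that remain between Theorem~\ref{thmES} and \eqref{eqnUpper}.

Inequality \eqref{eqnES1} comes from a bound on the $L_1$ norm of $\log|F|$, and for this norm we obtain the exact exponent. Let $A$ be a finite set of positive integers, let $w(a)$ be a nonzero integer for each $a$ in $A$, and let $\chi$ be a Dirichlet character. Put $n=\sum_{a\in A}|w(a)|$ and
\begin{equation}\label{eqnPTG}
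P(t)=\sum_{a\in A}w(a)e(at),\qquad T=P+\overline P,\qquad
G(t)=\sum_{l=1}^\infty\frac{\chi(l)}{l}T(lt).
\end{equation}
The series converges in $L_2$. If $\chi=1$ and $w(a)$ counts the indices $j$ with $a_j=a$, then $G=-2\log|F|$.

\begin{thm}\label{thmL1}
Let $G$ be given by \eqref{eqnPTG}. If $n$ is sufficiently large in terms of $\chi$, then
\begin{equation}\label{eqnL1}
\norm{G}_1\geq(\log n)^2e^{-C\sqrt{\log\log n}}.
\end{equation}
Further, if $P(t)=e(t)+e(2t)+\cdots+e(nt)$, then $\norm{G}_1\ll(\log n)^2$.
\end{thm}

It is useful to compare this with Littlewood's conjecture, proved by Konyagin \cite{Konyagin} and by McGehee, Pigno and Smith \cite{MPS}, which gives $\norm{T}_1\gg\log|A|$. Recovering $T$ from $G$ by M\"obius inversion costs a factor $\log n$, so that theorem yields only a constant lower bound for $\norm{G}_1$. Bourgain and Chang \cite{BC} bounded $\norm{\log|F|}_1$ from below when $A$ has a large dissociated subset. For $w=1$ and the nonprincipal character modulo~$3$, the function $G$ occurs in Bourgain's work on sum-free sets \cite{Bourgain}, and Bedert \cite{Bedert} proved that $\norm{G}_1\gg\log\log n$ after passing to a Freiman-isomorphic copy of $A$. Likewise, \eqref{eqnES2} is not a direct consequence of the recent polynomial bounds in Chowla's cosine problem \cite{BedertChowla,JMTZ}. The relation between the two problems, found by Atkinson \cite{Atkinson}, bounds $f_*(n)$ from above.

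The proofs use two devices that have counterparts in \cite{BMV}: multiplication by a bounded analytic function, which brings the extreme coefficients into play, and averaging over roots of unity. Section~\ref{secSums} contains the estimates obtained from these devices, and section~\ref{secProofs} contains the proofs of Theorems~\ref{thmES} and~\ref{thmL1}.

\section{Norms and averages of exponential sums}\label{secSums}

We write $|E|$ for the measure of a subset of $\Tor$ or the size of a set of integers, and $\norm{x}$ for the distance from $x$ to the nearest integer. Whereas \cite{BMV} uses Blaschke products, we use analytic multipliers that are small on a prescribed set, as in \cite{MPS}.

\begin{lemma}\label{lemOuter}
Let $v\geq0$ be bounded and measurable on $\Tor$. There is a function $\Theta$ with no negative frequencies such that $|\Theta|\leq1/(1+v)$, $\Re\Theta\geq0$, and
\[
\int_0^1(1-\Re\Theta)\,dt\leq\norm{v}_1,\qquad\norm{1-\Theta}_2\leq\sqrt2\,\norm{v}_2.
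\]
\end{lemma}

\begin{proof}
Let $V$ be analytic in the unit disc, with real part the Poisson integral of $v$ and with $V(0)=\norm{v}_1$. Let $\Theta$ be the boundary function of $1/(1+V)$. Its mean is $1/(1+\norm{v}_1)$. Also $|1-\Theta|\leq|V|$ and $\norm{V}_2^2\leq2\norm{v}_2^2$.
\end{proof}

\begin{cor}\label{corEdge}
Let $g$ be a trigonometric polynomial, and let $g^+$ be the sum of its terms of frequency at least $x$. If $\lambda>0$, $\Lambda=\{|g^+|\geq\lambda\}$, and $v$ is as above, then
\[
\int_0^1\frac{|gg^+|}{1+v}\,dt\geq\lambda^2\left(|\Lambda|-\norm{v}_1\right).
\]
\end{cor}

\begin{proof}
All frequencies of $g^+\Theta$ are at least $x$, so $\int\overline gg^+\Theta=\int|g^+|^2\Theta$. The real part of this is at least $\lambda^2\int_\Lambda\Re\Theta\geq\lambda^2(|\Lambda|-\norm{v}_1)$.
\end{proof}

The next statement is a known stable form of Littlewood's conjecture (compare the appendix of \cite{Bedert}). We include its short proof.

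\begin{cor}\label{corStable}
Let $s$ and $J$ be positive integers, and let $S\subset\Ints$ be finite with $|S|\geq2\cdot100^Js$. If $\norm{g-\sum_{a\in S}e(at)}_2^2\leq s$, then $\norm{g}_1\geq(J-2)/4$.
\end{cor}

\begin{proof}
Starting from the largest element, take consecutive blocks $S_1,\ldots,S_J$ of $S$ with $|S_j|=100^js$. Let $g_j=|S_j|^{-1}\sum_{a\in S_j}e(at)$, let $\Theta_j$ correspond to $v=|g_j|$, and put $\Phi=\sum_jg_j\prod_{i>j}\Theta_i$. Then $\norm{\Phi}_2\leq s^{-1/2}$. Since $|g_j|\leq2(1-|\Theta_j|)$, telescoping gives $|\Phi|\leq2$.

The only frequencies that the $j$th term of $\Phi$ can share with $S$ lie in $S_1\cup\cdots\cup S_j$. Its inner product with $\sum_{a\in S}e(at)$ therefore differs from $1$ by at most $(2|S_j|)^{1/2}\sum_{i>j}\norm{1-\Theta_i}_2\leq2/9$. Hence $2\norm{g}_1\geq\Re\int\overline g\Phi\geq J/2-1$.
\end{proof}

From now on $P$, $T$ and $G$ are as in \eqref{eqnPTG}. The following lemma, a variant of the dense model in \cite{Bedert}, controls the size of the frequencies.

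\begin{lemma}\label{lemModel}
Suppose that $n$ is large, $\norm{T}_1\leq M$, and $M\geq\log n$. There is a map $\varphi:A\to\Ints\setminus\{0\}$ with $\log|\varphi(a)|\ll M^7$ such that, for all integers $c_a$ with $\sum|c_a|\leq n^5$, we have $\sum c_aa=0$ if and only if $\sum c_a\varphi(a)=0$.
\end{lemma}

\begin{proof}
Let $\lambda=(\lambda_1,\ldots,\lambda_d)$ list a maximal subset of $A$ with distinct subset sums. Each $a\in A$ equals $\epsilon_a\cdot\lambda$ for some $\epsilon_a\in\{0,\pm1\}^d$. Rudin's inequality \cite[Chapter 4]{TV} gives $\norm{\sum\pm e(\lambda_it)}_q\ll\sqrt{qd}$ for $q\geq2$. For $q=\log n$ we have $\norm{T}_{q/(q-1)}\ll M$, since $|T|\leq2n$. H\"older's inequality now gives $d\ll M\sqrt{qd}$, so $d\ll M^3$.

Let $\mathcal B$ be the set of integer vectors in $[-n^5,n^5]^d$. Consider the space of vectors orthogonal to every $b\in\mathcal B$ with $b\cdot\lambda=0$. It contains $\lambda$, and by Cramer's rule it has a basis of integer vectors $u_1,u_2,\ldots$ with entries at most $(dn^5)^d$ in absolute value. Put $Z=3(dn^5)^{d+1}$ and $\lambda'=\sum Z^iu_i$. For $b\in\mathcal B$, we have $b\cdot\lambda'=0$ exactly when every $b\cdot u_i$ vanishes, that is, exactly when $b\cdot\lambda=0$. Take $\varphi(a)=\epsilon_a\cdot\lambda'$.
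\end{proof}

We next describe the set on which $P$ is large. A \textit{strip} of modulus $D$ and width $\delta$ is a set $\{t\in\Tor:\norm{Dt-\alpha}\leq\delta\}$, where $D$ is a positive integer. We use the following results on a finite set $V\subset\Ints$, where $K\geq2$.
\begin{itemize}
\item[(a)] (Balog--Szemer\'edi--Gowers \cite[Chapter 2]{TV}.) If $a_1+a_2=a_3+a_4$ has at least $|V|^3/K$ solutions in $V$, then some $V'\subset V$ has $|V'|\geq K^{-O(1)}|V|$ and $|V'+V'|\leq K^{O(1)}|V'|$.
\item[(b)] (Pl\"unnecke--Ruzsa \cite[Chapter 6]{TV}.) If $|V+V|\leq K|V|$, then the sumset $3V-2V$ has at most $K^5|V|$ elements.
\item[(c)] (Sanders \cite[Theorem 1.1]{Sanders}.) If $|V+V|\leq K|V|$, then $2V-2V$ contains a proper symmetric progression of dimension $O((\log K)^6)$ and size at least $|V|\exp(-O((\log K)^7))$.
\end{itemize}

\begin{lemma}\label{lemStrips}
Suppose that $|A|=B$, $\max A\leq X$, and $\norm{P}_1\leq Y$, where $Y$ is large and $\log B\geq(\log Y)^8$. Then $\{|P|\geq B/Y\}$ is covered by $Y^{O(1)}$ strips of modulus at most $2X$ and width $B^{-c/(\log Y)^6}$.
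\end{lemma}

\begin{proof}
For $V\subset A$, let $P_V$ be the part of $P$ with frequencies in $V$, and let $E(V)$ be the number of solutions in (a). Since $1\leq|w(a)|\leq Y$,
\[
|V|\leq\int P\overline{P_V}\leq\norm{P}_1^{1/2}\norm{P}_2^{1/2}\norm{P_V}_4\leq Y^2(BE(V))^{1/4}.
\]
As in \cite{Bedert}, we apply (a) repeatedly until fewer than $B/(2Y^2)$ elements of $A$ remain. This removes $Y^{O(1)}$ disjoint sets $V$, each with $|V|\geq BY^{-O(1)}$ and $|V+V|\leq Y^{O(1)}|V|$. If $|P(t)|\geq B/Y$, then $|P_V(t)|\geq BY^{-C}$ for one of these sets.

Fix such a $V$. By (c), $2V-2V$ contains $\{mD:|m|\leq N\}$ for some integers $1\leq D\leq2X$ and $N\geq B^{c/(\log Y)^6}$. Partition $\Ints$ into $N$-term progressions of difference $D$. Those meeting $V$ lie in $3V-2V$, so by (b) there are at most $Y^{O(1)}B/N$ of them. If the points $Dt_i$ are $1/N$-separated in $\Tor$, then Cauchy's inequality and the large sieve inequality on each progression give
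\[
\sum_i|P_V(t_i)|^2\leq\frac{Y^{O(1)}B}{N}\cdot2N\norm{P_V}_2^2\leq Y^{O(1)}B^2.
\]
A maximal such family with $|P_V(t_i)|\geq BY^{-C}$ therefore has $Y^{O(1)}$ members. The strips $\norm{Dt-Dt_i}\leq1/N$ give the required cover.
\end{proof}

For a positive integer $k$, define the average over $k$th roots of unity by
\[
\Av_kg(s)=\frac1k\sum_{kt=s}g(t),\qquad\text{so that}\qquad
\int_0^1g(t)h(kt)\,dt=\int_0^1h(s)\,\Av_kg(s)\,ds.
\]
The last two lemmas of this section estimate such averages. They will allow us to separate the terms of $G$ from one another.

\begin{lemma}\label{lemFirst}
Let $Q\geq10$. A strip of modulus $D$ and width $Q^{-10}$ is contained in a strip $\Sigma'$ of modulus $D'=qD$, for some integer $q\leq Q^4$, with the following property. Let $\kappa(t)$ be the least positive integer $k\leq Q$ with $kt\in\Sigma'$, or $0$ if there is none. If $(l,D')=1$, then for every $s$,
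\[
\Av_l1_{\{l\nmid\kappa\}}(s)\leq\frac2Q+\sum_{j\mid l,\ j>1}\frac1j.
\]
\end{lemma}

\begin{proof}
Let the strip be $\norm{Dt-\alpha}\leq Q^{-10}$. If $\norm{q\alpha}\leq2Q^{-6}$ for some positive integer $q\leq Q^4$, take $\Sigma'=\{t:\norm{qDt}\leq3Q^{-6}\}$. Otherwise leave the strip unchanged.

As $t$ runs over the solutions of $lt=s$, the point $kD't$ runs evenly over $l/(k,l)$ equally spaced points. So the proportion with $kt\in\Sigma'$ is at most $6Q^{-6}+(k,l)/l$. If $l>Q^3$, summing over $k\leq Q$ proves the lemma. If $l\leq Q^3$, the spacing exceeds $6Q^{-6}$, and the proportion is at most $(k,l)/l$. It then suffices to show that distinct nonzero values $k$ of $\kappa$ on these solutions have distinct values of $(k,l)$.

If the strip was unchanged, each such $k$ satisfies $\norm{kDs-l\alpha}\leq Q^{-7}$. Two distinct values would give $\norm{(k_1-k_2)l\alpha}\leq2Q^{-6}$, which was excluded. In the other case $D't$ is within $3Q^{-6}/k$ of a fraction $b/k$, and $(b,k)=1$ because $k$ is minimal. Then $D's$ is within $3Q^{-3}$ of a fraction with exact denominator $k/(k,l)$. Distinct fractions with denominators at most $Q$ are at least $Q^{-2}$ apart, so $s$ determines $k/(k,l)$, as required.
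\end{proof}

\begin{lemma}\label{lemSplit}
Suppose that $|A|=B$, $\max A\leq X$, $\norm{P}_1\leq M$, and $10\leq Q\leq B^{1/2}$. Let $\theta>0$, put $\Sigma=\{|P|\geq\theta\}$ and $\beta=\int_\Sigma|P|$, and suppose that $\Sigma$ is covered by $J\geq1$ strips of width $Q^{-10}$. Let $\KK$ be a set of integers in $(1,Q]$ that are coprime to the moduli of these strips and whose prime factors all exceed $z$, where $z\geq(8M^2Je^{\pi\beta})^{12}$. Suppose that no integer in $[1,2X]$ has more than $N$ divisors in $\KK$, where $N\geq1$. Then $P$ is a sum $P'+P''$ of two trigonometric polynomials such that, for every $s$,
\begin{align}
\sum_{k\in\KK}\frac1k\Av_k1_{\{|P'|>Bk^{-5/4}\}}(s)&\ll J(\log Q)^2z^{-1/6},\label{eqnSplit1}\\
\sum_{k\in\KK}\Av_k|P''|(s)&\ll M^{3/2}N(\theta B)^{1/2}.\label{eqnSplit2}
\end{align}
\end{lemma}

\begin{proof}
Let $P_1=P1_\Sigma$. Since $P(-t)=\overline{P(t)}$, the Fourier coefficients $w_1(a)$ of $P_1$ are real. With $\sinc x=(\sin\pi x)/(\pi x)$, define
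\[
P''(t)=\sum_{a\in A}w(a)\sinc(w_1(a))e(at),\qquad P'=P-P''.
\]

We have $1-\sinc x=x\sum_jc_jx^j$ with $\sum|c_j|\beta^j\leq\pi e^{\pi\beta}$. Hence $P'=P_1*g$, where $g=\sum c_jP*P_1^{*j}$ satisfies $\norm{g}_1\leq\pi Me^{\pi\beta}$. Since $|P_1|\leq MB$,
\[
|P'(t)|\leq MB\int_{t-\Sigma}|g|.
\]
Let $U\geq z$. If $U<k\leq2U$ and $|P'(t)|>Bk^{-5/4}$, then one of the strips, say $\Sigma_0$ with modulus $D$, satisfies
\begin{equation}\label{eqnHeavy}
\int_{t-\Sigma_0}|g|>\frac{(2U)^{-5/4}}{MJ}.
\end{equation}
Two sets $t-\Sigma_0$ are disjoint if their values of $Dt$ are more than $2Q^{-10}$ apart. Therefore \eqref{eqnHeavy} confines $Dt$ to a union of at most $8M^2Je^{\pi\beta}U^{5/4}\leq U^{4/3}$ arcs of length $4Q^{-10}$.

For $k\in\KK\cap(U,2U]$, the values of $Dt$ with $kt=s$ are $k$ equally spaced points. Let $p_k$ be the proportion of them in these arcs, and put $\eta=(\log Q)/z$. At most $\eta k$ residues modulo $k$ fail to be coprime to $k$. So at least $k^2(p_k-\eta)_+^2$ ordered pairs of the points in the arcs differ by a fraction with exact denominator $k$. An ordered pair of arcs determines such a fraction, hence $k$, and hence the two points. It follows that $\sum_k(p_k-\eta)_+^2\leq U^{2/3}$, and Cauchy's inequality gives $\sum_k(p_k-\eta)_+/k\ll U^{-1/6}$. Summing over $U=z,2z,4z,\ldots$ and over the strips, we obtain \eqref{eqnSplit1}.

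Since $w(a)$ is an integer,
\[
|w\sinc w_1|\leq\pi^{-1}|\sin\pi w_1|+|w-w_1|\leq2|w-w_1|.
\]
Thus $\norm{P''}_2\leq2\norm{P-P_1}_2\leq2(\theta M)^{1/2}$. Define a measure $\sigma$ by $\int h\,d\sigma=\sum_{k\in\KK}\Av_kh(s)$. Then $|\hat\sigma(m)|$ is at most the number of divisors of $m$ in $\KK$. Let $K_X$ be the Fej\'er kernel with coefficients $(1-|m|/X)_+$. As $P=P*(2K_{2X}-K_X)$, the even function $W=|P|*(2K_{2X}+K_X)$ majorizes $|P|$. It has degree at most $2X$, with $\norm{W}_1\leq3M$ and $\norm{W}_2^2\leq9M^2B$. For any function $\xi$ with $|\xi|\leq1$,
\begin{align*}
\sum_{a\in A}w(a)^2\left|\int e(at)\xi(t)\,d\sigma(t)\right|^2
&\leq\iint|(P*P)(t-t')|\,d\sigma(t)\,d\sigma(t')\\
&\leq\sum_m\widehat W(m)^2|\hat\sigma(m)|^2\leq9M^2(Q^2+BN^2).
\end{align*}
Choose $\xi$ so that $\xi P''=|P''|$. Since $w(a)^2\geq1$, Cauchy's inequality gives \eqref{eqnSplit2}.
\end{proof}

\section{Proofs of the theorems}\label{secProofs}

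In the proof of Theorem~\ref{thmL1} we find about $\log n$ disjoint sets on which $T$ has substantial mass. We then show that, on average over $k$, the term $\chi(k)T(kt)/k$ is not cancelled on the preimages of these sets under $t\mapsto kt$. The sum over $k$ supplies the second logarithm. The preliminary sieve is that of Bourgain \cite{Bourgain}.

\begin{proof}[Proof of Theorem~\ref{thmL1}]
Put $L=\log n$ and $\Gamma=\exp\sqrt{\log L}$. For a finite set $\PP$ of primes, let $G_\PP(t)$ be the sum of $\chi(l)T(lt)/l$ over the integers $l\leq n^2$ with no prime factor in $\PP$. Any subseries of $G$ with $l>n^2$ has $L_2$ norm at most $2n(\sum_{l>n^2}l^{-2})^{1/2}\leq2$. In particular $\norm{G-G_\emptyset}_1\leq2$, so $\norm{G}_1\ll L\norm{T}_1$. The usual bound for the Dirichlet kernel now gives the second assertion. Also, the operator $g(t)\mapsto g(t)-\chi(p)g(pt)/p$ removes the terms with $p\mid l$, so
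\begin{equation}\label{eqnSieve}
\norm{G_\PP}_1\leq\norm{G}_1\prod_{p\in\PP}\left(1+\frac1p\right)+2.
\end{equation}

To prove \eqref{eqnL1} we may assume that $\norm{G}_1\leq L^2$. Taking all primes up to $n^2$ in \eqref{eqnSieve}, we get $\norm{T}_1\ll L^3$. Apply Lemma~\ref{lemModel} and replace each frequency $a$ by $|\varphi(a)|$. The new frequencies are distinct, and the moments $\int|G_\emptyset|^{2j}$ with $2j\leq n^3$ are unchanged. We have $|G_\emptyset|\leq n^2$, and by Jackson's theorem $|x|$ is within $1$ of an even polynomial of degree $O(n^2)$ on $[-n^2,n^2]$. So $\norm{G}_1$ changes by $O(1)$.

We may therefore assume that $X=\max A$ satisfies $\log X\leq L^{O(1)}$, and still $\norm{T}_1\ll L^3$. Any sum of consecutive terms of $T$ has $L_1$ norm $O(L^3\log2X)$. Choose $M=L^{O(1)}$ exceeding all these norms and $\log2X$. Then $|w(a)|\leq M$, so $|A|\geq n^{1/2}$. Define
\[
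y_0=\lceil\exp((\log L)^3)\rceil,\qquad y_{i+1}=y_i^{100},\qquad Y=y_I,
\]
where $I$ is the least integer with $\Gamma^I\geq2M$. Since $I\ll\sqrt{\log L}$, we have $\log Y\leq\Gamma^{O(1)}$. Note that $y_0$ exceeds any fixed power of $L$. Call $B$ a \textit{level} if it is an integer power of $Y^2$ lying in $[n^{1/4},n^{1/2}]$. There are $\gg L/\log Y$ levels.

\smallskip
\textit{Step 1: a set for each level.}
For real $u$, write $\Delta_ug(t)=2g(t)-g(t+u)-g(t-u)$. We treat the levels in decreasing order. To each level $B$ we attach a number $u=u_B$ and a set $E_B$ with $|E_B|\leq Y/B$, so that the sets $E_B^*=E_B+\{0,\pm u_B\}$ are pairwise disjoint.

Let $P_B$ be the sum of the $B$ terms of $P$ of highest frequency, and let $x$ be its lowest frequency. Let $\beta(\theta)$ be the integral of $|P_B|$ over $\{|P_B|\geq\theta\}$. The coefficients are integers, so
\[
\max\{B,\norm{P_B}_\infty\}\leq\norm{P_B}_2^2\leq\norm{P_B}_\infty\beta(\theta)+\theta M.
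\]
Hence $1/2\leq\beta(B/y_i)\leq M$ for every $i$. By the choice of $I$, there is $y=y_i$ with $i<I$ for which the number $\beta=\beta(B/y^{100})$ satisfies
\[
1/2\leq\beta\leq\Gamma\beta(B/y).
\]

The probability density $x\sinc^2(xu)$ on $\mathbb R$ has Fourier transform supported in $[-x,x]$. The mean of $\Delta_uP_B$ with respect to it is therefore $2P_B$. The range $|u|>y/x$ has probability at most $1/y$, so we can fix $u$ with $|u|\leq y/x$ and
\[
\int_{\{|P_B|\geq B/y\}}|\Delta_uP_B|\geq2\beta(B/y)-\frac{4M}y\geq\frac\beta\Gamma.
\]
Put $g=\Delta_uT$ and $g^+=\Delta_uP_B$. The domain of this integral has measure at most $My/B$, so the points with $|g^+|<B/y^2$ contribute at most $M/y$. Also $|g^+|\leq4MB$. By dyadic decomposition, there is $\lambda\in[B/y^2,4MB]$ such that $\Lambda=\{|g^+|\geq\lambda\}$ and $m=\lambda|\Lambda|$ satisfy
\[
\frac{\beta}{\Gamma\log y}\ll m\leq\int_\Lambda|g^+|\leq4\beta+\frac{4B|\Lambda|}{y^{100}}\leq6\beta.
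\]

Let $Z=\bigcup_{B'>B}E_{B'}^*+\{0,\pm u\}$, so that $|Z|\leq18/(YB)$. Define
\[
E_B=\{|g^+|\geq\lambda/y\}\setminus Z,\qquad
v=\frac{m}{24\beta\lambda}|g^+|1_\Lambda+y^41_Z.
\]
Then $E_B^*$ misses the earlier sets, $|E_B|\leq y^4/B$, and $\norm{v}_1\leq|\Lambda|/2$. The function $|g^+|/(1+v)$ is at most $24\beta\lambda/m$ everywhere, and at most $\lambda/y$ outside $E_B$. Corollary~\ref{corEdge} gives
\[
\frac m2\leq\frac{24\beta}m\int_{E_B}|g|+\frac{4M}y,
\]
and therefore
\begin{equation}\label{eqnMass}
\int_{E_B}|\Delta_uT|\geq\beta\,\Gamma^{-O(1)}.
\end{equation}

\smallskip
\textit{Step 2: removing the terms with $l\nmid k$.}
Let $\Sigma_B=\{|P_B|\geq B/y^{100}\}$, with the value of $y$ chosen for $B$. Then $E_B^*\subset\Sigma_B+\{0,\pm u,\pm2u\}$. By Lemma~\ref{lemStrips}, all the sets $\Sigma_B$ and $E_B^*$ are covered by one family of $J\leq Y^{O(1)}$ strips of width $Q^{-10}$, where $\log Q=cL/(\log Y)^6$. Enlarge each strip as in Lemma~\ref{lemFirst}. Now let $\kappa(t)$ be the least positive integer $k\leq Q$ for which $kt$ lies in some enlarged strip, or $0$ if there is none.

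Put $z=(JY)^{20}$, so that $z\leq Q$. Let $\PP$ consist of the primes up to $z$ and the primes dividing the modulus of an enlarged strip. There are $O(J(M+L))$ primes of the second kind, so the reciprocals of the primes in $\PP$ exceeding $z$ have sum at most $1$. The product in \eqref{eqnSieve} is thus $O(\log z)\leq\Gamma^{O(1)}$.

A nonzero value of $\kappa(t)$ is also its value for one of the individual strips. So if $l\leq n^2$ has no prime factor in $\PP$, Lemma~\ref{lemFirst} gives
\begin{equation}\label{eqnFirst}
\Av_l1_{\{l\nmid\kappa\}}\leq J\left(\frac2Q+O\left(\frac Lz\right)\right)\leq\frac1Y.
\end{equation}
Summing over these $l$, we find that
\[
\sum_l\frac1l\int_{\{l\nmid\kappa\}}|T(lt)|\,dt\leq\frac{(1+2L)M}Y\leq1.
\]
For $k\leq Q$ with no prime factor in $\PP$, define
\[
H_k(t)=\sum_{l\mid k}\frac{\chi(l)}lT(lt),\qquad
\Omega(B,k)=\{t:\kappa(t)=k,\ kt\in E_B^*\}.
\]
The sets $\Omega(B,k)$ are pairwise disjoint. Hence
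\begin{equation}\label{eqnTotal}
\sum_B\sum_k\int_{\Omega(B,k)}|H_k|\leq\norm{G_\PP}_1+1\leq\Gamma^{O(1)}\norm{G}_1+3.
\end{equation}

\smallskip
\textit{Step 3: removing the proper divisors of $k$.}
Fix a level $B$, with its parameters $x$, $y$, $u$ and $\beta$. Put $z_B=ze^{40\beta}$ and $r=\lceil4\log L\rceil$. Consider the primes $p\notin\PP$ with $z_B<p\leq Q^{1/r}$. Let $\KK$ be the set of products of at most $r$ distinct such primes, including $1$, and let $S=\sum_{k\in\KK}1/k$. If all squarefree products $k$ of these primes are weighted by $1/k$, the mean number of prime factors is $\sum1/(p+1)\leq r/2$. Markov's inequality and Mertens' theorem give
\begin{equation}\label{eqnS}
S\geq\frac12\prod_p\left(1+\frac1p\right)\gg\frac{\log Q}{r\log z_B}\geq\frac L\beta\,\Gamma^{-O(1)}.
\end{equation}
This remains true if the range of primes is empty.

An integer in $[1,2X]$ has at most $(2M+1)^r\leq y_0$ divisors in $\KK$. Apply Lemma~\ref{lemSplit} to $P_B$ and $\KK\setminus\{1\}$, with $\theta=B/y^{100}$ and with $z_B$ in place of $z$. We obtain $P_B=P'+P''$, where the left side of \eqref{eqnSplit1} is at most $1/Y$ and that of \eqref{eqnSplit2} is at most $B/y^{40}$.

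For $k\in\KK$, say that $t$ is \textit{$k$-regular} if $\kappa(t)=k$ and $|P'(lt)|\leq Bj^{-5/4}$ for every factorization $k=lj$ with $j>1$. Suppose that $kt=s\in E_B^*$. Then $1\leq\kappa(t)\leq k$, so the first condition fails only if $k\nmid\kappa(t)$. Moreover, $lt$ runs evenly over the solutions of $jt'=s$ as $t$ runs over those of $kt=s$. Since $\KK$ is closed under taking divisors, \eqref{eqnFirst} and \eqref{eqnSplit1} show that
\[
\sum_{k\in\KK}\frac1k\Av_k1_{\{\text{not $k$-regular}\}}(s)\leq\frac{2S}Y\qquad(s\in E_B^*).
\]
Let $R_k$ be the set of $t$ such that $kt\in E_B$ and the three points $t$, $t\pm u/k$ are $k$-regular. Applying the last inequality at $s$ and $s\pm u$, for $s\in E_B$, we get
\begin{equation}\label{eqnMain}
\sum_{k\in\KK}\frac1k\int_{R_k}|(\Delta_uT)(kt)|\,dt\geq\frac S2\int_{E_B}|\Delta_uT|.
\end{equation}
The set $R_k+\{0,\pm u/k\}$ lies in $\Omega(B,k)$, and $|\chi(k)|=1$ because $z$ exceeds the modulus of $\chi$. So, by integrating $|\Delta_{u/k}H_k|$ over $R_k$,
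\begin{equation}\label{eqnDiff}
4\int_{\Omega(B,k)}|H_k|\geq\frac1k\int_{R_k}|(\Delta_uT)(kt)|\,dt
-\sum_{\substack{lj=k\\ j>1}}\frac1l\int_{R_k}|(\Delta_{u/j}T)(lt)|\,dt.
\end{equation}

Write $T=2\Re P'+2\Re P''+T_0$. Then $T_0$ has degree less than $x$ and $\norm{T_0}_1\leq M$, so Bernstein's inequality gives $\norm{\Delta_{u/j}T_0}_1\leq(2\pi y/j)^2M$. By regularity, the last integral in \eqref{eqnDiff} is at most
\[
8|E_B|Bj^{-5/4}+2\int_{E_B}\Av_j|\Delta_{u/j}P''|+(2\pi y/j)^2M.
\]
This bound does not depend on $l$. By \eqref{eqnSplit2}, applied at $s$ and $s\pm u$, its sum over $j\in\KK\setminus\{1\}$ is $O(y^4z^{-1/4}+y^{-36}+My^2/z)$, which is at most $1/y$. The subtracted terms in \eqref{eqnDiff} therefore total at most $S/y$ as $k$ runs over $\KK$. Combining this with \eqref{eqnMass}, \eqref{eqnS} and \eqref{eqnMain}, we conclude that
\[
\sum_{k\in\KK}\int_{\Omega(B,k)}|H_k|\geq S\beta\,\Gamma^{-O(1)}\geq L\,\Gamma^{-O(1)}.
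\]
Summing over the levels and using \eqref{eqnTotal}, we obtain $\norm{G}_1\geq L^2\Gamma^{-O(1)}$, which is \eqref{eqnL1}.
\end{proof}

The first part of Theorem~\ref{thmES} follows quickly. For the second part we use the one-sided bound on $\log|F|$ to construct an average of translates of the exponent set that contradicts Corollary~\ref{corStable}. High convolution powers were used in the cosine problem by Ruzsa \cite{Ruzsa}, and almost integer-valued averages by Green and Sanders \cite{GS}. The splitting argument is modelled on the stable regularity lemma of Malliaris and Shelah \cite{MS}.

\begin{proof}[Proof of Theorem~\ref{thmES}]
Take $\chi=1$ and $G=-2\log|F|$. Since $\log|F|$ has mean zero, $\int\log^+|F|=\norm{G}_1/4$. For $0<p<\infty$, Jensen's inequality gives
\[
\exp\left(\frac p4\norm{G}_1\right)\leq\int_0^1\max\{1,|F|^p\}\,dt\leq2\norm{F}_p^p.
\]
Now \eqref{eqnES1} follows from Theorem~\ref{thmL1}, the case $p=\infty$ by passing to the limit.

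Suppose next that the exponents are distinct. Put $K=2\log\norm{F}_\infty$ and $M=10(K+1)\log n$. It suffices to prove that $\log n\ll(\log M)^8$. Let $\mu$ and $\tau$ denote the M\"obius and divisor functions. The sums
\[
\sum_{j\leq n^3}\frac{\mu(j)}jG(jt)\qquad\text{and}\qquad\sum_{j\leq n^3}\frac1jG(jt)
\]
differ from $T(t)$ and from $W_1(t)=\sum_{l\leq n^3}\tau(l)T(lt)/l$, respectively, by functions of $L_2$ norm at most $2n(\sum_{l>n^3}\tau(l)^2/l^2)^{1/2}\leq1$. Since $G\geq-K$, we have $|G|\leq G+2K$. It follows that, almost everywhere,
\[
|T|\leq W=W_0+W_1+W_2,
\]
where $W_0=2K\sum_{j\leq n^3}1/j\leq M-2$ and $\norm{W_2}_2\leq2$. In particular $\norm{T}_1\leq M$, and Lemma~\ref{lemModel} applies.

The coefficient $\widehat W_1(m)$ is the sum of $\tau(l)/l$ over the representations $|m|=la$ with $l\leq n^3$ and $a\in A$. The nonzero integer $m'=l\varphi(a)$ is the same for all these representations, and $\log|m'|\ll M^7$. Hence
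\[
0\leq\widehat W_1(m)\leq\prod_{p\mid m'}\left(1-\frac1p\right)^{-2}\leq H,\qquad\text{where }H=\lceil C(\log M)^2\rceil.
\]
Put
\[
d=\lceil2000H^2\log M\rceil,\qquad\epsilon=M^{-2}100^{-40H},
\]
and let $r$ be the least integer with $4^{-r}\leq\epsilon^d$. Then $r\ll(\log M)^7$, so we are done unless $M^{2r}\leq n$. We assume this inequality and derive a contradiction.

For a finite nonempty set $V\subset\Ints$, put $g_V(t)=|V|^{-1}\sum_{b\in V}e(-bt)$. The Fourier coefficient $u_V(x)$ of $Tg_V$ is the proportion of $b\in V$ with $x+b\in A\cup(-A)$. We claim that
\begin{equation}\label{eqnSmooth}
\norm{Tg_V}_1\leq6H\qquad\text{whenever }|V|\geq\epsilon^dn.
\end{equation}
Indeed, $\sum_m\widehat W_1(m)\leq M^2n\leq4^rn$, so
\[
\norm{\widehat W}_{\ell^{2r}}\leq M+2Hn^{1/(2r)}\leq3Hn^{1/(2r)}.
\]
Choose $h$ with $|h|\leq|T|$ and $hg_V=|Tg_V|$. Since $|h^{*r}|\leq W^{*r}$, Parseval's identity gives $\norm{\hat h}_{\ell^{2r}}\leq\norm{\widehat W}_{\ell^{2r}}$. By H\"older's inequality,
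\[
\norm{Tg_V}_1=\frac1{|V|}\sum_{b\in V}\hat h(b)\leq3H\left(\frac n{|V|}\right)^{1/(2r)}\leq6H.
\]

Call $V$ \textit{good} if $|V|\geq\epsilon^dn$ and no value of $u_V$ lies in $[\epsilon,1-\epsilon]$. We show that every finite set of at least $n$ integers has a good subset. If one does not, we may split it repeatedly to form a complete binary tree of depth $d$, as follows. At a node $V$, choose $x$ with $u_V(x)\in[\epsilon,1-\epsilon]$, and divide the elements $b$ of $V$ according to whether $x+b\in A\cup(-A)$. Each child has at least $\epsilon|V|$ elements.

Attach to each node the unweighted mean of the functions $g_V$ over the leaves $V$ at or below it. Define $q\in(1,2]$ by $1/q=1-1/\log M$, and write $\norm{h}_T=(\int|h|^q|T|)^{1/q}$. At a leaf we have $\norm{g_V}_T\leq6H$, by \eqref{eqnSmooth}. If $h_0$ and $h_1$ are attached to the children of a node split at $x$, then
\[
1=\left|\int_0^1T(t)(h_1(t)-h_0(t))e(-xt)\,dt\right|\leq M^{1/\log M}\norm{h_1-h_0}_T\leq3\norm{h_1-h_0}_T.
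\]
The uniform convexity inequality for $L_q$, $1<q\leq2$, states that \cite{BCL}
\[
\frac{\norm{h_0}_T^2+\norm{h_1}_T^2}2\geq\Bigl\lVert\frac{h_0+h_1}2\Bigr\rVert_T^2+(q-1)\Bigl\lVert\frac{h_1-h_0}2\Bigr\rVert_T^2.
\]
So the mean square of the norms increases by at least $1/(36\log M)$ from each depth to the next. This gives $d\leq36^2H^2\log M$, contrary to the choice of $d$.

Now remove disjoint good sets from $A\cup(-A)$ until fewer than $n$ elements remain. Their union $U$ has $|U|\geq n$ and $u_U(0)=1$. By Cauchy's inequality,
\[
1\leq\norm{Tg_U}_1^2\leq M\int|T||g_U|^2\leq Mn^{-1/2}\norm{Tg_U}_2.
\]
As $g_U$ is a convex combination of the functions $g_V$ of the removed sets, some good $V$ satisfies $\sum_xu_V(x)^2\geq n/M^2$. Let $S=\{x:u_V(x)>1-\epsilon\}$. Since $V$ is good and $\sum_xu_V(x)=2n$, we have
\[
\sum_x\bigl(u_V(x)-1_S(x)\bigr)^2\leq2\epsilon n,\qquad|S|\geq\frac n{M^2}-2\epsilon n\geq\frac n{2M^2}.
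\]
Also $\epsilon n\geq4^{-r}n\geq1$. Corollary~\ref{corStable} therefore applies with $s=\lceil2\epsilon n\rceil$ and $J=30H$. It gives $\norm{Tg_V}_1\geq(30H-2)/4>6H$, which contradicts \eqref{eqnSmooth}. This proves \eqref{eqnES2}.
\end{proof}

We remark that Theorem~\ref{thmL1} permits negative values of $w$. Every product of cyclotomic polynomials has the form $\pm\prod_a(1-z^a)^{w(a)}$, and $\sum w(a)$ is the order of its zero at $z=1$. Hence \eqref{eqnES1} holds for every product of cyclotomic polynomials that is divisible by $(1-z)^n$.

The exponent $2$ in \eqref{eqnES1} cannot be raised by estimating the $L_1$ norm of $\log|F|$ alone. For example, if $F(z)=(1-z)(1-z^2)\cdots(1-z^n)$, then this norm is $O((\log n)^2)$ by Theorem~\ref{thmL1}, although $\norm{F}_\infty$ grows exponentially with $n$ (see \cite{BC}).

\end{document}
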